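\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{parskip}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
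\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\bk}{\overline{k}}
\newcommand{\bK}{\overline{K}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Optimal strong approximation in four variables]{Ramanujan graphs and optimal strong approximation for all quaternary forms over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the optimal strong approximation conjecture of Sardari and Zargar for every non-degenerate quadratic form in four variables over $\FF_q[t]$ and every modulus prime to the target, as soon as the odd prime power $q$ exceeds an absolute constant. The exponent is exactly $4$ for each such $q$, the dependence on the form is explicit, and the solution may also be approximated at infinity. No hypothesis on Kloosterman sums is needed. As a special case, the Morgenstern Ramanujan graph $X^{q,g}$ has diameter at most $4\deg g+O(1)$.
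\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}
A connected $(q+1)$-regular graph $X$ is Ramanujan if its adjacency eigenvalues other than $\pm(q+1)$ are at most $2\sqrt q$ in absolute value. Lubotzky, Phillips and Sarnak~\cite{LPS} showed that such a graph has diameter at most $2\log_q|X|+O(1)$. For odd $q$ and $g\in\FF_q[t]$ prime to $t(t-1)$, Morgenstern~\cite{Mor} built Ramanujan graphs $X^{q,g}$ from the quadratic form
\[F_M=x_1^2-\nu x_2^2-(t-1)(x_3^2-\nu x_4^2),\qquad \nu\in\FF_q\text{ a non-square}.\]
Sardari and Zargar~\cite{SZ2} conjectured that for these graphs the constant $2$ can be lowered to $\frac43+\varepsilon$, and gave families for which $\frac43$ cannot be lowered.

Their conjecture is a special case of a Diophantine one. Let $q$ be odd, let $F$ be a quadratic form in four variables over $\FF_q[t]$ of discriminant $\Delta\neq0$, and consider the system
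\begin{equation}\label{maineq}
F(x)=f,\qquad x\equiv\lambda\bmod g,\qquad x\in\FF_q[t]^4 .
\end{equation}
Call it \emph{locally soluble} if it can be solved over the completion of $\FF_q[t]$ at each prime, and $F(x)=f$ can be solved over $K_\infty=\FF_q(\!(1/t)\!)$.

\begin{conjecture}[Sardari--Zargar]\label{conj}
Suppose that $(f\Delta,g)=1$, that $\gcd(\Delta^\infty,f)$ is bounded, and that \eqref{maineq} is locally soluble. If $\deg f\geq(4+\varepsilon)\deg g+O_{\varepsilon,F}(1)$, then \eqref{maineq} has a solution.
\end{conjecture}

This is \cite[Conjecture 1.2]{SZ2}, with the condition on $\gcd(\Delta^\infty,f)$ taken from~\cite{SZ1}; see Remark~\ref{rem:flat}. It is proved in~\cite{SZ1} with $6$ in place of $4$. The main theorem of~\cite{SZ2} is that a twisted Linnik--Selberg conjecture would imply Conjecture~\ref{conj} for the one form $F_M$ and irreducible $g$.

We prove the conjecture unconditionally, for all $F$ and $g$, over every sufficiently large field of odd order. Let $f^\flat$ be the part of $f$ prime to the finitely many primes at which $F$ is anisotropic. Let $\omega=\omega_F(f)$ be the number of primes dividing $f$ modulo which $\Delta$ is a non-square. We call $F$ \emph{definite} if it is anisotropic over $K_\infty$.

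\begin{theorem}\label{main}
There are absolute constants $q_0$ and $C$ such that the following holds for every odd prime power $q\geq q_0$ and every $F$. Let $f,g$ be coprime nonzero polynomials, and suppose that \eqref{maineq} is locally soluble. If
\begin{equation}\label{threshold}
\deg f^\flat\geq4\deg g+C\big(1+\deg\Delta+\omega_F(f)\big),
\end{equation}
then \eqref{maineq} has a solution.

Suppose moreover that $F$ is definite, that $x_\infty\in K_\infty^4$ satisfies $F(x_\infty)=f$, and that \eqref{threshold} holds with $\deg g+\kappa$ in place of $\deg g$, for an integer $\kappa\ge0$. Then the solution can be chosen with $\deg F(x-x_\infty)\leq\deg f-2\kappa$.
\end{theorem}

Since $\omega_F(f)\le\varepsilon\deg f+O_{\varepsilon,q}(1)$, Conjecture~\ref{conj} follows for all odd $q\geq q_0$. Note that $q_0$ depends on neither $\varepsilon$ nor $F$. If $\Delta$ is a square, or $f$ has boundedly many prime factors, the threshold is $4\deg g+O_F(1)$. For definite forms this is best possible up to the additive constant \cite[Proposition 1.7]{SZ1}. The second assertion likewise replaces $6$ by $4$ in the approximation at infinity of \cite[Theorem 1.8]{SZ1}, for definite forms. Over $\mathbb Z$ the corresponding question is whether $S^3$ has covering exponent $\frac43$; see~\cite{Sar,BKS}.

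\begin{corollary}\label{graphs}
For odd $q\geq q_0$ and every $g$ prime to $t(t-1)$, the graph $X^{q,g}$ has diameter at most $4\deg g+O(1)$. For irreducible $g$ this is $\frac43\log_q|X^{q,g}|+O(1)$.
\end{corollary}

Let us describe the proof and its sources. The solutions of \eqref{maineq} are the rational points of a projective intersection of quadrics. We compare its number of points with the number for a neighbouring lattice, in the sense of Kneser, by bounding the support of vanishing cycles. This way of counting goes back to Deligne and to Hooley and Katz~\cite{Hoo}. The closest uses of such geometry over function fields are by Shende and Tsimerman~\cite{ST} and Sawin~\cite{Saw}. We prove local acyclicity by regluing at an auxiliary point, a device familiar from the geometric Langlands programme; compare~\cite{BG}. The support is controlled at the hyperplane at infinity, where we meet the spaces of sections of quadric surface fibrations studied by Hassett and Tschinkel~\cite{HT}.

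At the exponent $4$ the support need not have large codimension. The main point of the paper is that its large components fall into nearly disjoint clusters, none of which is fixed by Frobenius, because $F$ is anisotropic. They therefore contribute nothing to the traces in high degree. When the box containing the solutions is very thin this argument gives no saving. There we slice down to three variables and use Waldspurger's formula, as in the work on Duke's theorem in~\cite{CU,AT}.

\begin{remark}\label{rem:flat}
One cannot replace $f^\flat$ by $f$. Every solution of $F_M(x)=(t-1)^{2j}$ is $(t-1)^j$ times one of the $q+1$ solutions of $F_M(x)=1$, so most admissible classes modulo $g$ are missed however large $j$ is.
\end{remark}

\begin{remark}
We do not prove Conjecture~\ref{conj} for $q<q_0$, and we have not computed $q_0$. The error terms contain factors exponential in $\deg f$, such as sums of Betti numbers, and a small power of $q^{\deg f}$ has to beat them. The twisted Linnik--Selberg conjecture is neither used nor proved.
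\end{remark}

\section{Recollections on quadratic lattices}\label{lattices}
In this section we restate \eqref{maineq} in terms of vector bundles on $\PP^1$ and recall the expected number of solutions.

\subsection{Notation}
Put $k=\FF_q$, $k_m=\FF_{q^m}$, $K=k(t)$ and $\bK=\bk(t)$. A place $v$ has completion $K_v$, integers $O_v$, uniformizer $\varpi$ and residue field of size $|v|$. The adeles are $\Ad$. Let $B(x,y)=F(x+y)-F(x)-F(y)$. Let $\beta\le1+\deg\Delta$ be the total degree of the places dividing $\Delta\infty$. Implied constants are absolute unless we say otherwise. We shall choose small absolute constants $\eta$ (in Section~\ref{ternary}) and then $c$ (in Section~\ref{neighbours}); the large constants $C_1$ and $q_0$ are chosen last.

If $F$ is not definite, then strong approximation for $\Spin(F)$~\cite{Pra} solves \eqref{maineq} with no condition on degrees. \emph{From now on $F$ is definite.} By Springer's theorem it is then anisotropic over $k_m(t)$ for all odd $m$. Also $\Delta$ is a square in $K_\infty$. So either $\Delta$ is a square in $K$ (the \emph{square case}), or it is not a square in $\bK$ (the \emph{non-square case}). By an isotropic subspace we mean one on which $F$ vanishes identically. In the non-square case $\bK^4$ has no isotropic planes.

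\subsection{Models}
We use the local theory of maximal lattices from~\cite{OM}.

\begin{definition}
A \emph{model} $V$ consists of a vector bundle $V$ on $\PP^1$ with generic fibre $K^4$, a line bundle $L$ with generic fibre $K$, and vectors $x_v\in K_v^4$, such that each place has one of the following types.
\begin{itemize}
\item[(M)] We have $x_v=0$ and $f\in L_v$, and $V_v$ is maximal subject to $F(V_v)\subset L_v$. If $F$ is anisotropic at $v$, then $L_v=fO_v$.
\item[(P)] We have $F(x_v)=f$, $L_v=\varpi^efO_v$ with $e\geq2$, and $V_v=\Lambda_v\perp\varpi^eO_vx_v$. On $\Lambda_v$ the form $F/(\varpi^ef)$ is $\langle u_1,u_2,\varpi^\epsilon u_3\rangle$, with units $u_i$ and $\epsilon\in\{0,1\}$.
\end{itemize}
For $v\nmid\Delta\infty$ we require that $V_v$ be self-dual for $L_v$ in type (M), and that $\epsilon=0$ and $e$ be even in type (P). We let $N(V)$ be the number of $x\in K^4$ with $F(x)=f$ and $x\in x_v+V_v$ for all $v$.
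\end{definition}

In both types $F-f$ maps $x_v+V_v$ into $L_v$. In type (P) it is, in coordinates,
\begin{equation}\label{parab}
\varpi^ef\,\big(u_1y_1^2+u_2y_2^2+\varpi^\epsilon u_3y_3^2+\varpi^ey_4^2+2y_4\big).
\end{equation}
At every point $B$ has elementary divisors $1,1,\varpi^\epsilon,\varpi^e$ relative to $L$, where $\epsilon\le e\leq1$ in type (M). Let $\Lambda$ be the span of the first three diagonalizing vectors. Looking at its discriminant, we see that
\begin{equation}\label{content}
F\not\equiv0\bmod\varpi^{\epsilon+1}L\quad\text{on every saturated sublattice of rank two of }\Lambda,
\end{equation}
also after extending scalars to $\bk$.

Write $\deg L=2T$, let $2n$ be the degree of the discriminant $\Delta_V$ of $B\colon V\otimes V\to L$, and put
\[\chi=2T-n,\qquad V=\bigoplus_{i=1}^4\cO(m_i),\qquad m_1\geq\dots\geq m_4 .\]
Then $\sum m_i=2T+\chi$. Anisotropy gives $m_1\leq T$, and hence $m_4\geq T-n$. When $T\le\chi$ we have
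\begin{equation}\label{m3}
m_3\leq\chi-m_4/3 .
\end{equation}

\begin{lemma}\label{model}
Under the hypotheses of the second assertion of Theorem~\ref{main}, with $C$ large in terms of $C_1$, there is a model all of whose solutions have the required properties, and for which
\begin{equation}\label{standing}
T-n\geq C_1(\beta+\omega).
\end{equation}
\end{lemma}
\begin{proof}
At $v\nmid g\Delta\infty$ take $V_v=O_v^4$ and $L_v=O_v$. Next let $v\mid\Delta$ and $a=\ord_v\Delta$, and suppose that $\ord_vf\geq a+2$; then $v\nmid g$. Rescaling an orthogonal basis gives a sublattice $M\subset O_v^4$ whose diagonal entries have order $a$ or $a+1$. A lattice $M'\supset M$ that is maximal for $\varpi^aO_v$ lies in $\varpi^{-1}M$. If $F$ is isotropic at $v$, take $V_v=\varpi M'$ and $L_v=\varpi^{a+2}O_v$. Otherwise take $V_v=\{x:F(x)\in fO_v\}\subset\varpi M'$.

At the other places take type (P), with $x_v$ a local solution. For finite $v$, the discriminant of $O_v^4\cap x_v^\perp$ divides $f\Delta$, which has order $O(\ord_v\Delta)$. Two of its three diagonal entries have orders of the same parity. So we can rescale an orthogonal basis to obtain $\Lambda_v$ with $V_v\subset gO_v^4$ and $e=2\ord_vg+O(\ord_v\Delta)$. At infinity we can take $e=2\kappa+2$ or $2\kappa+3$. Now
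\[2T\geq\deg f^\flat-2(\deg g+\kappa)-O(1+\deg\Delta),\qquad n\leq\deg g+\kappa+O(1+\deg\Delta).\qedhere\]
\end{proof}

The first assertion of the theorem is the case $\kappa=0$. It therefore remains to show that $N(V)>0$ for this model.

\subsection{The mean of $N(V)$}
The group $\Spin(F)(\Ad)$ acts on models. By the Siegel--Weil formula~\cite{Wei}, the mean of $N(hV)$ over $h\in\Spin(F)(K)\backslash\Spin(F)(\Ad)$ is the Tamagawa volume of the set of adelic solutions, namely
\[\mu(V)=q^{\chi+3}\prod_v\mathfrak s_v,\qquad\mathfrak s_v=\lim_{i\to\infty}|v|^i\operatorname{Prob}_{x\in x_v+V_v}\big(F(x)-f\in\varpi^iL_v\big).\]
Counting smooth points modulo $v$ gives $\mathfrak s_v\geq1-|v|^{-1}$. Here we use \eqref{parab} in type (P), and in type (M) either a hyperbolic plane or, at anisotropic places, a binary norm form. Moreover $\mathfrak s_v=1\pm|v|^{-2}$ outside $O(T)$ places. Hence
\begin{equation}\label{mean}
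\mu(V)\geq2^{-O(T)}q^\chi .
\end{equation}

\section{The obstructed sections}\label{obstructed}
In this section we work over $\bk$. The bundle $V$ is a model. In the non-square case we also allow finitely many of its self-dual stalks to be replaced by other self-dual lattices over $\bk$. We assume that $T\leq\chi$ and $m_1\leq\chi$.

Let $\fg=\bigwedge^2V\otimes L^{-1}$. It is a lattice in $\mathfrak{so}(F)$, where $a\wedge b$ acts by $x\mapsto B(x,a)b-B(x,b)a$. For $0\ne x\in\bK^4$ let $\fg x$ be the image sheaf of $A\mapsto Ax$. We call $x$ \emph{obstructed} if $H^1(\fg x)\neq0$.

We identify a subspace of $\bK^4$ with the subbundle of $V$ that it spans. An isotropic line is \emph{short} if its degree exceeds $m_3$. The \emph{exceptional subspaces} are the short lines, the isotropic planes containing a short line, and the isotropic planes of degree at least $\chi+2$. Let $I=\{x\in H^0(V):F(x)=0\}$.

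\begin{proposition}\label{dimension}
There is an absolute constant $C_2$ such that, if $C_2\beta\leq\sigma\leq m_4/C_2$, then:
\begin{enumerate}[(i)]
\item there are finitely many exceptional subspaces;
\item $\dim I\leq\chi+O(\beta)$;
\item the obstructed $x\in I$ lying in no exceptional subspace form a set of dimension at most $\chi-\sigma$.
\end{enumerate}
\end{proposition}

The proof comes after three lemmas. For an isotropic line $y$ of degree $j$, define the effective divisor $r$ by $B(y,V)=L\otimes\cO(-r)\otimes y^{-1}$; that is, $r$ is the divisor of zeros of $B\colon y\otimes V\to L$. It divides $\Delta_V$, so it has finitely many possible values. We have
\begin{equation}\label{perp}
\deg y^\perp=\chi+j+\deg r .
\end{equation}

\begin{lemma}\label{planes}
Every isotropic plane $W$ has degree at most $\chi+\beta$. Only finitely many have degree at least $\chi+2$.
\end{lemma}
\begin{proof}
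We are in the square case, so $V$ is defined over $k$. Enlarge it to $V^\sharp$ by dividing the last basis vector by $\varpi^{\lfloor e/2\rfloor}$ at each place of type (P). Then $F(V^\sharp)\subset L$, so anisotropy gives $\deg(W\cap V^\sharp)\leq2T$. By \eqref{content}, the last coordinate is not zero modulo $\varpi$ on $W\cap V^\sharp$. Hence $\deg W\leq2T-\sum\lfloor e/2\rfloor\leq\chi+\beta$.

The map $V/W\to W^*\otimes L$ has cokernel of length $n$. This cokernel is cyclic at each point. Otherwise $W$ would reduce to the radical modulo $\varpi$, we would have $\epsilon=1$, and $F$ would have order one on a vector of $W$ congruent to the third basis vector. A tangent vector at $W$ to the scheme of isotropic subbundles is an alternating map $W\to W^*\otimes L$ that factors through $V/W$. By cyclicity, it is a section of a line bundle of degree $2T-\deg W-n=\chi-\deg W$. So planes of degree at least $\chi+2$ are isolated points of a scheme of finite type.
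\end{proof}

\begin{lemma}\label{second}
Let $Z$ be a smooth variety of isotropic sections of a twist of $V$, contained in a coset of a linear space $\cK$. Let $\Theta$ be its tangent space at $x$. Then $B(x,\Theta)=0$, and the span $B(\Theta,\Theta)$ lies in $B(x,\cK)$. In particular $\dim\cK\geq\dim Z+\dim B(\Theta,\Theta)$.
\end{lemma}
\begin{proof}
Differentiate $F(x)=0$ twice in local coordinates on $Z$. This gives $B(x,\partial_ix)=0$ and $B(\partial_ix,\partial_jx)=-B(x,\partial_i\partial_jx)$.
\end{proof}

\begin{lemma}\label{strata}
Fix $0\leq j\leq m_3$ and $r$. The sections of the isotropic lines with these invariants form a set of dimension at most
\[\chi-\tfrac16\min(j+\deg r,\,m_4)+O(\beta).\]
\end{lemma}
\begin{proof}
We must bound $j+\dim Z$, where $Z\subset H^0(V(-j))$ is a smooth irreducible variety of generators of such lines. The lines lie in the subsheaf $V'=\{a\in V:B(a,V)\subset L(-r)\}$. It contains $V(-r)$, and by the elementary divisors it has colength at least $3\deg r-\beta$ in $V$. For $y\in Z$ write
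\[(y^\perp\cap V')/y=\cO(a_1)\oplus\cO(a_2),\qquad a_1\geq a_2 .\]
The image of $V'$ under $B(y,\cdot)$ has degree at least $2T-j-2\deg r$, so $a_1+a_2\leq\chi-\deg r+\beta$. The tangent space $\Theta$ of $Z$ at $y$ maps to $H^0(\cO(a_1-j)\oplus\cO(a_2-j))$ with kernel of dimension at most one.

If $F$ vanishes on $\cO(a_1)$, this summand comes from an isotropic plane $W\supset y$. Then $\cO(a_2)$ contains $(y^\perp/W)(-r)$, and $a_2-j\geq\chi-\deg W\geq-\beta$ by \eqref{perp}. In this case, and also when $a_2\geq j$, we get $j+\dim Z\leq\chi-j-\deg r+O(\beta)$.

In the remaining case $a_2<j$ and $2a_1\leq2T-\deg r$. By \eqref{m3},
\[j+\dim Z\leq\max(a_1,j)+2\leq\chi-\min(\tfrac12\deg r,\tfrac13m_4)+2 .\]
Furthermore, the products of pairs from a $d$-dimensional space of polynomials span at least $2d-1$ dimensions. So $\dim B(\Theta,\Theta)\geq2\dim Z-3$, and Lemma~\ref{second} gives
\[3\dim Z-3\leq h^0(V(-j))\leq2T+\chi-3j-\min(j,m_4)+4 .\]
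Thus $j+\dim Z\leq\chi-\frac13\min(j,m_4)+3$. Use this bound if $j\geq\deg r$, and the previous one otherwise.
\end{proof}

The \emph{order} of a linear form $\alpha$ on the sections of a line bundle is the least degree of an effective divisor $d$ such that $\alpha$ kills all sections vanishing on $d$. We use Sylvester's theorem on Hankel matrices \cite[\S1.3]{IK}:
\begin{itemize}
\item[(H)] if the pairing $\alpha(uu')$ on $H^0(\cO(a))\times H^0(\cO(a'))$ has rank $\rho\leq\min(a,a')$, then $\alpha$ has order $\rho$.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{dimension}]
Short lines lie in the plane $\cO(m_1)\oplus\cO(m_2)$, which is not isotropic. So there are at most two of them. Each lies in at most two isotropic planes, and its sections have dimension at most $\chi+1$. Parts (i) and (ii) now follow from Lemmas~\ref{planes} and~\ref{strata}.

Let $0\ne x\in I$ span the line $y$, and put $w=\dv(x)+r$. There is an exact sequence
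\[0\longrightarrow\fg x=y^\perp(-w)\longrightarrow V(-w)\xrightarrow{\ B(x,\cdot)\ }L(-2w)\longrightarrow0 .\]
By Lemma~\ref{strata}, in proving (iii) we may assume that $\deg w\leq12\sigma$. Suppose that (iii) fails. Fixing $w$ and the restriction of $x$ to $w$ costs $O(\sigma)$ dimensions. So there is a smooth irreducible variety $Z$ of obstructed, non-exceptional sections with the same $w$, lying in one coset of $H^0(V(-w))$, with $\dim Z\geq\chi-O(\sigma)$. We derive a contradiction in four steps. The constant $C_2$ is chosen afterwards, so that every term $O(\sigma)$ is small compared with $m_4\le T\le\chi$.

For $x\in Z$, let $A_x\subset H^0(L(-2w))^*$ be the annihilator of $B(x,H^0(V(-w)))$. It is dual to $H^1(\fg x)$, so it is nonzero. If $\deg d\leq m_4-\deg w$, then $H^0(V(-w))$ surjects onto $L(-2w)|_d$. Therefore
\begin{equation}\label{order}
\text{no nonzero element of $A_x$ has order $O(\sigma)$.}
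\end{equation}
Put $U=(y^\perp/y)(-w)=\cO(a_1)\oplus\cO(a_2)$ with $a_1\geq a_2$. Then $\deg U=\chi+O(\sigma)$. The form $B$ induces $b=(b_{ij})\colon\Sym^2U\to L(-2w)$. By \eqref{content} its cokernel has length at most $\beta$, and $\det b$ has divisor $\dv(\Delta_V)-2r$.

\emph{Step 1. For general $x\in Z$, the bundle $U$ has no isotropic line of degree at least $\chi/2-O(\sigma)$.}
Such a line comes from a non-exceptional isotropic plane $W\ni x$. The quotient $\fg x/W(-w)$ has degree $\chi-\deg W\geq-1$, so $H^1(W(-w))\neq0$. Hence $W$ is the sum of a line of degree at most $\deg w$ and a line $y'$ of degree at least $\chi/2-O(\sigma)$. The line $y'$ is not short, it determines $W$ up to two choices, and $h^0(W)\leq h^0(y')+O(\sigma)$. By Lemma~\ref{strata} applied to $y'$, these $x$ form a set of dimension at most $\chi-m_4/12+O(\sigma)<\dim Z$.

\emph{Step 2. The kernel of $b$.}
Let $x$ be general, with tangent space $\Theta$, and let $D_x\subset H^0(L(-2w))^*$ be the annihilator of $B(\Theta,\Theta)$. By Lemma~\ref{second}, $A_x\subset D_x$. By Step 1, $b_{11}\neq0$. Hence $a_1\leq T\leq\chi$ and $h^0(U)\leq\chi+O(\sigma)$. The image of $\Theta$ in $H^0(U)$ thus has codimension $O(\sigma)$. So there is $\rho=O(\sigma)$ such that $\alpha\circ b$ has rank at most $\rho$ on $H^0(U)$ for all $\alpha\in D_x$.

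If $a_2<\rho$, then $a_1\geq T-O(\sigma)$ and $b_{11}$ has degree $O(\sigma)$. Applying (H) to $\alpha(b_{11}\,\cdot)$ then contradicts \eqref{order}. So $a_2\geq\rho$, and (H) applies to all three $\alpha(b_{ij}\,\cdot)$. Thus each $\alpha\in D_x$ kills
\begin{equation}\label{killed}
b\big(H^0((\Sym^2U)(-d))\big)
\end{equation}
for some effective $d$ of degree $O(\sigma)$.

Write $\ker b=\cO(c_1)\oplus\cO(c_2)$ with $c_1\geq c_2$. Then
\[c_1+c_2=3\chi-2T+O(\sigma)\geq\chi-O(\sigma).\]
If $H^1((\ker b)(-d))$ vanished, $\alpha$ would have order at most $\deg d+\beta$. So \eqref{order} gives $c_2\leq O(\sigma)$, and therefore $c_1\geq\chi-O(\sigma)$. Let $s\colon\cO(c_1)\to\Sym^2U$ be the inclusion. If $\det s=0$, then $s$ is the square of an isotropic line of degree $c_1/2$, contrary to Step 1. So $\det s$ is a nonzero section of degree $2\deg U-2c_1=O(\sigma)$. In particular $c_1\le\deg U$ and $c_2\geq-O(\sigma)$. It follows that the space \eqref{killed} has codimension $O(\sigma)$.

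\emph{Step 3. The union of the $D_x$, for general $x\in Z$, has dimension $O(\sigma)$.}
Let $Q=\Sym^2U/\cO(c_1)$. The space \eqref{killed} equals $b(H^0(Q(-d)))$. So it suffices to show that the pairs $(Q,b)$ depend, up to isomorphism, on $O(\sigma)$ parameters.

The determinant restricts to a binary quadratic form on $Q^*=s^\perp\subset(\Sym^2U)^*$. Its discriminant is a nonzero constant times $\det s$. In a splitting of $Q^*$, its coefficients have degrees $h-i$, $h$, $h+i$, where $h=O(\sigma)$ and $i\geq0$. If $i\leq h$, there are $O(\sigma)$ parameters. If $i>h$, the first coefficient vanishes and the second does not. An automorphism of $Q^*$ then reduces the third modulo the second, and again $O(\sigma)$ parameters remain.

Fix this binary form. The section $b$ of $Q^*\otimes L(-2w)$ represents $\det b$, whose divisor has finitely many possibilities. Factor the form into two linear forms over an extension of $\bK$ of degree at most two. Their values at $b$ have finitely many possible divisors. Hence $b$ lies in a set of dimension at most two.

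\emph{Step 4. Conclusion.}
By Step 3 we may shrink $Z$, keeping $\dim Z\geq\chi-O(\sigma)$, so that one $\alpha\neq0$ lies in every $A_x$. Steps 1--3 apply to the new $Z$ and give $\dim B(\Theta,\Theta)\geq2T-O(\sigma)$. Now $Z$ lies in a coset of the kernel $\cK$ of $\alpha\circ B$ on $H^0(V(-w))$. By Lemma~\ref{second}, $\dim\cK\geq2T+\chi-O(\sigma)$, so $\alpha\circ B$ has rank $O(\sigma)$.

Let $(B_{ij})$ be the Gram matrix of $V$. Its entries are binary forms of degrees $2T-m_i-m_j$ with no common zero. By (H), there is a nonzero form $d$ of degree $O(\sigma)$ such that $\alpha(d\,\cdot)$ kills the ideal $(B_{ij})$ in the relevant degree, which is $2T-O(\sigma)$. As $B$ is non-degenerate, some $B_{ij}$ with $i\leq2$ and $j\leq3$ is nonzero. Its degree is at most
\[2T-m_2-m_3=m_1+m_4-\chi\leq m_4 .\]
The ideal also contains a form of degree $2T-2m_4$ prime to it. It therefore contains all forms of degree at least $2T-m_4$. So $\alpha$ has order $O(\sigma)$, which contradicts \eqref{order}.
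\end{proof}

\section{The neighbouring models $V^\Pi$}\label{neighbours}
In this section we compare the numbers of solutions of neighbouring models. Let $V^+$ be a model with line bundle $L^+$. Let $p\nmid\Delta$ be a prime of type (M) such that $\Delta$ is a square modulo $p$ and $f\in pL_p^+$. Fix one ruling of the quadric in $V_p^+/pV_p^+$. For each of its $|p|+1$ isotropic planes $\Pi$, the preimage $V^\Pi\subset V^+$ of $\Pi$ is a model with line bundle $L^+(-p)$. We write $T,n,\chi$ for the common invariants of the $V^\Pi$.

\begin{proposition}\label{compare}
There is $c=c(\eta)>0$ with the following property. Suppose that $T-n\geq C_1\beta$ and
\[m_4(V^+)\geq\eta T,\qquad\deg p\leq\eta T/20,\qquad T-n+\tfrac12\deg p\geq\eta T/50 .\]
Then $|N(V^\Pi)-N(V^{\Pi'})|\leq2^{O(T)}q^{\chi-cT}$ for any two planes $\Pi,\Pi'$ of the ruling.
\end{proposition}

The proof closes the section. Let $\widetilde V$ be the bundle of pairs $(x,z)$ with $z\in O_v$ and $x\in zx_v+V_v$ for all $v$. It is an extension of $\cO$ by $V$. Put
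\[X(V)=\{F(x)=fz^2\}\subset\PP H^0(\widetilde V).\]
For odd $m$ it has no $k_m$-points with $z=0$. So $\#X(V)(k_m)$ is the number $N_m(V)$ of solutions over $k_m(t)$.

Let $\cB(V)\subset X(V)$ be the set where $x$ is obstructed. It is closed. Indeed, by Serre duality $x$ is obstructed if and only if some nonzero $\theta\in\Hom(\fg,\Omega^1_{\PP^1})$ kills the stabilizer $\bigwedge^2x^\perp$ of $x$. Viewing $\theta$ in $\bigwedge^2\bK^4$ by means of $B$, this is the bilinear condition $x\wedge\theta=0$.

The planes $\Pi$ are the $k$-points of the Weil restriction $S$ of $\PP^1$ from the residue field of $p$. Geometrically $S=(\PP^1)^{\deg p}$. It carries a family of bundles $V_s$. Over the open set where $H^1(V_s)=0$, the $X(V_s)$ form a projective family $\pi\colon\cX\to S$.

\subsection{The support of the vanishing cycles}

\begin{lemma}\label{acyclic}
The map $\pi$ is universally locally acyclic near every unobstructed $\bk$-point of $\cX$.
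\end{lemma}
\begin{proof}
Let $(x_0,z_0)$ represent such a point over $s_0$, and put $V=V_{s_0}$. Let $R$ be the completed local ring at $(s_0,x_0,z_0)$ of the total space of the bundle $s\mapsto H^0(\widetilde V_s)$. Let $(x,z)$ be the universal section, $\mathfrak m$ the maximal ideal, and $\mathfrak n$ the ideal of the fibre over $s_0$. At each point $a$ above $p$ we have $V_s=\gamma_aV$, with $\gamma_a$ orthogonal and $\gamma_a\equiv1\bmod\mathfrak n$. Choose another point $o$, of type (M), at which $V$ is self-dual and $x_0$ does not vanish. Let $\fg'$ be the space of sections of $\fg$ away from $o$ and the points $a$.

We construct compatible $A_i\in\fg'\otimes\mathfrak n/\mathfrak n\mathfrak m^i$ such that the orthogonal map $\gamma=(1+A_i)(1-A_i)^{-1}$ satisfies
\[\gamma\gamma_aV_a=V_a\ \text{ for all }a,\qquad\gamma x\in V_o\qquad\text{over }R/\mathfrak n\mathfrak m^i .\]
Take $A_0=0$. Given $A_i$, lift it arbitrarily, and put $J=\mathfrak n\mathfrak m^i/\mathfrak n\mathfrak m^{i+1}$. The orthogonal group of $V_a$ is smooth, so $(1+X_a)\gamma\gamma_a$ preserves $V_a$ for some $X_a\in\mathfrak{so}(\bK_a)\otimes J$. At $o$, write $\gamma x=x'+\xi$ with $x'$ integral and $\xi\in\bK_o^4\otimes J$. Since $F(\gamma x)=F(x)$ is integral, so is $B(x_0,\xi)$. After changing $x'$ we may assume that $B(x_0,\xi)=0$. Then $\xi=-X_ox_0$ for some $X_o\in\mathfrak{so}(\bK_o)\otimes J$.

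Let $\fh=\ker(\fg\to\fg x_0)$. As $H^1(\fg x_0)=0$, the maps $\fh(\bK_o)\to H^1(\fh)\to H^1(\fg)$ are onto. So we may alter $X_o$ by an element of $\fh(\bK_o)\otimes J$ in such a way that $X_o$ and the $X_a$ are the polar parts of one $X\in\fg'\otimes J$. Then $A_{i+1}=A_i+X/2$ works.

Away from these points $\gamma$ preserves $\widetilde V$, since $\fg$ maps both $x_v$ and $V_v$ into $V_v$. In the limit, $(s,x,z)\mapsto(s,\gamma x,z)$ is a formal map over $S$ to $S\times H^0(\widetilde V)$. It is the identity over $s_0$, hence an isomorphism, and it preserves $F(x)-fz^2$. By Artin approximation \cite[Corollary 2.6]{Art}, the affine cone over $\cX$ is \'etale locally the product of $S$ with a fixed variety. The lemma follows.
\end{proof}

\begin{lemma}\label{swap}
Let $V$ be a model over $k$ satisfying the hypotheses of Proposition~\ref{dimension}. There is a closed $k$-subvariety $Y\subset\cB(V)$ of dimension at most $\chi-\sigma+1$ such that $\cB(V)\setminus Y$ is a finite disjoint union of open and closed subsets. These are permuted by Frobenius, and none is fixed by an odd power of Frobenius.
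\end{lemma}
\begin{proof}
Group the exceptional subspaces into \emph{clusters}. A short line and the isotropic planes containing it form one cluster, and every other exceptional plane is a cluster by itself. Two short lines span a plane defined over $K$, so no isotropic plane contains both. Thus the clusters are disjoint. An odd power of Frobenius fixing a cluster would fix an isotropic subspace, which is impossible.

Subspaces from different clusters meet at most in a line of degree at most $m_3$. By Proposition~\ref{dimension} and \eqref{m3}, there is a closed set $Y_0$ of dimension at most $d_0=\chi-\sigma-1$ such that $(\cB(V)\cap\{z=0\})\setminus Y_0$ is a disjoint union of closed subsets indexed by the clusters.

Let $Z$ be an irreducible component of $\cB(V)$ of dimension at least $d_0+3$. By Grothendieck's connectedness theorem \cite[XIII, \S2]{SGA2}, a hyperplane section of $Z$ stays connected when a closed set of dimension at most $\dim Z-3$ is removed. So $(Z\cap\{z=0\})\setminus Y_0$ belongs to exactly one cluster. If $Z$ and $Z'$ belong to different clusters, then $Z\cap Z'\cap\{z=0\}\subset Y_0$, and so $\dim Z\cap Z'\leq d_0+1$. Let $Y$ be the union of these intersections and of the smaller components.
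\end{proof}

\subsection{From general fibres to a special fibre}
In this subsection $m$ is odd, and constants in estimates involving $m$ may depend on everything except $m$. We take $\sigma$ to be an integer. By Proposition~\ref{dimension}(ii), there is an integer $D=\chi+O(\beta)$, with $D\geq\chi$, which bounds $\dim X(V)$ whenever that proposition applies. Put
\[w_0=D+\chi-\sigma+2 .\]

\begin{lemma}\label{specialize}
Let $S$ be any family as above, and let $s_0\in S(k)$ be such that $V_{s_0}$ satisfies the hypotheses of Proposition~\ref{dimension}. Suppose that there are numbers $\mu_m$ and a dense open $S'\subset S$ such that the mean of $|N_m(V_s)-\mu_m|^2$ over $S'(k_m)$ is $O(q^{mw_0})$. Then
\[N_m(V_{s_0})=\mu_m+O(q^{m(w_0+1)/2}).\]
\end{lemma}
\begin{proof}
We start with a consequence of Deligne's theorem~\cite{Del}. Let $\cM$ be a virtual lisse sheaf on a smooth geometrically connected variety, with pure constituents of weights greater than $w_0$. Suppose that its traces on $k_m$-points have variance $O(q^{mw_0})$ for odd $m$. Then
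\begin{equation}\label{constant}
\text{the trace on $\cM$ of a Weil group element of odd degree $m$ depends only on $m$.}
\end{equation}
Indeed, $\cM-\cM\otimes(-1)^{\deg}$ satisfies the variance bound in all degrees. Suppose it has geometrically non-constant constituents, and let $w'$ be their largest weight. By orthogonality, $q^{-mw'}$ times the variance has positive Ces\`aro mean, which is a contradiction.

Apply \eqref{constant} to the part of $\sum(-1)^iR^i\pi_*\Ql$ of weight greater than $w_0$. After shrinking $S'$, we get $N_m(V_s)=\mu_m+O(q^{mw_0/2})$ for \emph{every} $s\in S'(k_m)$. The point $s_0$ has an affine space as a neighbourhood. So we may pull the family back to a smooth curve over $k$ with a rational point $0$ mapping to $s_0$, and with generic point $\zeta$ mapping into $S'$. After shrinking the curve, $\dim\cX\leq D+1$.

In the Grothendieck group of $\cX$, write $\Ql=\sum\pm\cP$ with $\cP$ pure perverse of weight $w_\cP\leq D+1$ \cite[\S\S5.3--5.4]{BBD}. Generically $R^i\pi_*\cP$ is pure of weight $w_\cP+i$, and $H^i(\cX_0,\cP)$ has weights at most $w_\cP+i$. Put $i_\cP=w_0-w_\cP+1\geq\chi-\sigma+2$. By \eqref{constant}, a lift $\phi$ of the $m$-th power of Frobenius at $0$ has trace $\mu_m+O(q^{mw_0/2})$ on
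\begin{equation}\label{generic}
\sum_\cP\pm\sum_{i\geq i_\cP}(-1)^iH^i(\cX_{\overline\zeta},\cP).
\end{equation}

The shifted vanishing cycles functor $R\Phi[-1]$ is exact on perverse sheaves \cite[\S4]{Ill}. By Lemma~\ref{acyclic}, each $R\Phi\cP$ is therefore supported on $\cB=\cB(V_{s_0})$. With $Y$ as in Lemma~\ref{swap}, perversity gives $H^i(Y,R\Phi\cP)=0$ for $i\geq\dim Y$. So for $i\geq i_\cP$ we have
\[H^i(\cX_0,R\Phi\cP)=H^i_c(\cB\setminus Y,R\Phi\cP).\]
This is a direct sum whose summands $\phi$ permutes without fixing any. Hence $\phi$ has trace zero on it. Now use the exact sequence
\[\cdots\to H^i(\cX_0,\cP)\to H^i(\cX_{\overline\zeta},\cP)\to H^i(\cX_0,R\Phi\cP)\to\cdots\]
from degree $i_\cP$ onwards. Replacing $\cX_{\overline\zeta}$ by $\cX_0$ in \eqref{generic} changes the trace only by traces on subspaces of the $H^{i_\cP}(\cX_0,\cP)$, which have weights at most $w_0+1$. The groups with $i<i_\cP$ have weights at most $w_0$. The trace formula finishes the proof.
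\end{proof}

\begin{lemma}\label{variance}
In the square case, let $V$ be a model with $T\le\chi$, and let $\mu_m$ be the Tamagawa volume of its adelic solutions over $k_m(t)$. Then $V=V_{s_0}$ for some family $S$ as above and some $s_0\in S(k)$, such that the mean of $|N_m(V_s)-\mu_m|^2$ over $S(k_m)$ is $O(q^{m(\chi+4)})$.
\end{lemma}
\begin{proof}
After scaling, $F$ is the norm form of a quaternion division algebra. We work over $K'=k_m(t)$. Let $G$ be the group of elements of norm one, acting by left multiplication, and give $[G]=G(K')\backslash G(\Ad_{K'})$ its Tamagawa measure, of mass one. By Jacquet--Langlands and Drinfeld~\cite{Dri}, the complement $L_0^2$ of the constants in $L^2([G])$ is tempered at every split place.

Fix $x_1\in K^4$ of norm $f$, and let $\Omega$ be the set of $h$ such that $hx_1$ is an adelic solution. Then $\vol\Omega=\mu_m\ll q^{m(\chi+3)}$. At a place of type (P), the lattice $x_v^{-1}V_v$ is closed under products and conjugation, as one sees from its orthogonal basis. So $\Omega_v$ is a single coset $h_v\cU_v$ of a compact open subgroup. The same holds at anisotropic places of type (M). At the other places $V_v=\Hom(\Lambda,\Lambda')$ for lattices $\Lambda,\Lambda'$ of rank two. There $\Omega_v$ is a union of cosets of a group $\cU_v\cong\SL(\Lambda)$, one for each sublattice of $\Lambda'$ of a given index, and so it defines a classical Hecke operator. Put $\cU=\prod\cU_v$. By temperedness, convolution with $1_\Omega$ has norm $\ll(\vol\Omega\vol\cU)^{1/2}$ on $L_0^2$.

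The function $h\mapsto N_m(hV)$ is the image under this convolution of the periodization of $1_\cU/\vol\cU$. That periodization has mean one and squared norm $|G(K')\cap\cU|/\vol\cU$. The group $G(K')\cap\cU$ lies in a finite subring of the division algebra, so its order is at most $q^m+1$. Hence $\Psi(h)=|N_m(hV)-\mu_m|^2$ satisfies
\[\int_{[G]}\Psi\ll q^m\mu_m\ll q^{m(\chi+4)} .\]

Let $p'$ be a prime whose degree is a large power of $2$, so that it stays prime in $K'$. Write $V_{p'}=\Hom(\Lambda,\Lambda_0)$ and choose a neighbour $\Lambda_1\supset\Lambda_0$ in the tree. Let $S$ be the family of the $\Hom(\Lambda,\Lambda_s)$, where $\Lambda_s\subset\Lambda_1$ runs over the neighbours of $\Lambda_1$. The mean of $\Psi$ over $S(k_m)$ is one value of the normalized adjacency operator applied to $\Psi$. This operator has norm at most $2|p'|^{-m/2}$ on $L_0^2$. Both $\sup\Psi$ and the reciprocals of the volumes of the double cosets involved are at most $q^{Am}$, with $A$ independent of $m$ and $p'$. So for $\deg p'$ large the mean is $\int\Psi+O(1)$.
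\end{proof}

\begin{proof}[Proof of Proposition~\ref{compare}]
All $V_s$ contain $V^+(-p)$, so $m_4(V_s)\geq\eta T/2$. Take $\sigma=\lfloor4cT\rfloor$, with $c$ small in terms of $\eta$. Then Proposition~\ref{dimension} applies to every $V^\Pi$. We claim that there are numbers $\mu_m$, independent of $\Pi$, such that
\begin{equation}\label{odd}
N_m(V^\Pi)=\mu_m+O(q^{m(w_0+1)/2})\qquad(m\text{ odd}),
\end{equation}
with a constant independent of $m$. In the square case this follows from Lemmas~\ref{specialize} and~\ref{variance}, since the $V^\Pi$ are everywhere locally isometric.

Consider the non-square case. At each point above $p$, a short line of $V^+$ lies in exactly one plane of the ruling. Let $S'$ be the set of $s$ for which each short line of $V^+$ lies in the chosen plane at no more than one point. Its complement has codimension at least two, so $S'$ is geometrically simply connected. For $s\in S'$, every isotropic line of $V_s$ has degree at most
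\[\max\big(T-\tfrac12\deg p+1,\ m_3(V^+)\big)\leq\chi-\eta T/50+1 .\]
Here we used $m_1(V^+)\le T+\frac12\deg p$, and \eqref{m3} for $V^+$. A summand of degree greater than $T$ is isotropic, so also $m_1(V_s)\leq\chi$. Proposition~\ref{dimension} now applies to $V_s$, and there are no exceptional planes. Intersecting with $z=0$, we get $\dim X(V_s)\leq D$ and $\dim\cB(V_s)\leq\chi-\sigma$.

By Lemma~\ref{acyclic} and the semi-perversity of vanishing cycles, all specialization maps for $R^i\pi_*\Ql$ on $S'$ are bijective when $i\geq w_0$. These sheaves are therefore lisse, and hence geometrically constant. The others have weights less than $w_0$. So Lemma~\ref{specialize} gives \eqref{odd}.

The solutions of $V^\Pi$ are the points of an affine variety given by $O(T)$ quadratic equations in $O(T)$ variables. Its zeta function has $2^{O(T)}$ zeros and poles, by Bombieri~\cite{Bom}; see also~\cite{WZ}. Thus $N_m(V^\Pi)-N_m(V^{\Pi'})$ is a sum of $2^{O(T)}$ terms $\pm\gamma^m$. By \eqref{odd}, the terms with $|\gamma|>q^{(w_0+1)/2}$ cancel for all odd $m$, and in particular for $m=1$. Finally $(w_0+1)/2=\chi-\sigma/2+O(\beta)\leq\chi-cT$.
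\end{proof}

\section{The ternary slices}\label{ternary}
In this section we treat the models for which $m_4$ is too small for Proposition~\ref{compare}.

\begin{proposition}\label{thin}
There is an absolute constant $0<\eta<1/10$ such that, for $q\geq q_0$, the model of Lemma~\ref{model} has $N(V)>0$ whenever $m_4<\eta T$.
\end{proposition}

Let $V_3$ be the sum of the first three summands of $V$, and let $\delta\neq0$ be its discriminant. Then $\deg\delta=2(m_4+T-\chi)\leq2m_4$. As $H^1(V)=0$, some $x_0\in K^4$ lies in every $x_v+V_v$. For a section $u$ of the last summand $\cO(m_4)$, we seek $y\in H^0(V_3)$ with $F(x_0+u+y)=f$. Let $c_u$ be the orthogonal projection of $x_0+u$ to $V_3\otimes K$. It lies in the dual lattice $V_3^\#$, and the equation becomes
\begin{equation}\label{slice}
F(c_u+y)=D_u,\qquad y\in H^0(V_3),
\end{equation}
for some $D_u\in K$. The Gram determinant of its homogenization is
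\[\Gamma(u)=-2\delta D_u=\Delta_V(u+a)^2-2f\delta,\]
with $a$ rational and independent of $u$. It is a global section of degree $2T+\deg\delta\leq3T$.

\begin{lemma}\label{choose}
There is $u$ such that \eqref{slice} is soluble in $V_{3,v}$ for every $v$, and $\Gamma(u)$ is nonzero with at least $T$ geometric zeros of odd order.
\end{lemma}
\begin{proof}
For local solubility it suffices to have a smooth point modulo $v$. If $v\mid\Delta\infty$, the reduction of the quaternary quadric has two smooth points with independent gradients. One of these gradients is nonzero on $V_3$, so some class of $u$ modulo $v$ works.

Let $v\nmid\Delta\infty$. If $V_3$ is non-degenerate modulo $v$, every class works. Suppose that it is degenerate. In type (P) it then contains the radical, and the linear term of \eqref{parab} gives a smooth point. In type (M) the reduced equation is $x_1x_2+F_2(x_3,x_4)=f$, where $u$ determines $x_1$ bijectively. There is a smooth point unless $x_1=f=0$ and $F_2$ is anisotropic. So at most one class of $u$ is excluded, and only at the $\omega$ primes counted by $\omega_F(f)$.

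Fix a good class at the places dividing $\Delta\infty$, and at those of the $\omega$ primes with $|v|\leq2\omega$. These places have total degree at most $\beta+4\omega$. By \eqref{standing}, an affine space of sections $u$ of dimension at least $\omega+2$ remains. Each other prime excludes a proportion at most $1/(2\omega)$ of it. So at least half of these $u$ are locally soluble.

The rest is the derivative argument used for B\"uchi's problem~\cite{PV}. Choose directions $R,R'$ in the affine space with $R'/R=t$, and divide the space into lines $u+kR$. On a line, $\Gamma(u+\tau R)$ is a quadratic polynomial in $\tau$ with two distinct roots. Replacing $u$ by $u+a'R'$, with $a'\in k$, subtracts $a'$ from the derivatives of the roots. So a root has derivative zero on a proportion at most $2/q$ of the lines. Choose a line with no such root and with $J\geq q/3$ locally soluble points. Then $\Gamma\ne0$ at each of its points.

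The polynomial in $\tau$ has leading coefficient $\Delta_VR^2$ and discriminant $8f\delta\Delta_VR^2$. Use the first at places of type (M), and the second at places of type (P), where the section $f\Delta_V$ has order $\epsilon$. This shows that its content has degree at most $3m_4+2\beta\leq T/2$.

Choose an affine coordinate over $\bk$ whose pole is not a zero of any of the $J$ values of $\Gamma$, and let $\partial$ be the corresponding derivative. The resultant in $\tau$ of $\Gamma$ and $\partial\Gamma$ is nonzero, by the choice of the line, and has degree at most $12T$. Suppose that each of the $J$ values has fewer than $T$ zeros of odd order. Then each is divisible by a square $r_\tau^2$ with $\deg r_\tau>T/2$, and $r_\tau$ divides the resultant. At any point, all but two of the values vanish to the same order as the content. Hence $JT/2\leq24T+JT/4$, which is false for $q>288$.
\end{proof}

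\begin{proof}[Proof of Proposition~\ref{thin}]
Take $u$ as in Lemma~\ref{choose}. Let $G=\SO(V_3\otimes K)$, which is the projective group of a quaternion division algebra. By Hasse--Minkowski and Witt, there are $x\in V_3\otimes K$ and $h\in G(\Ad)$ with $F(x)=D_u$ and $h_v^{-1}x\in c_u+V_{3,v}$ for all $v$. The stabilizer of $x$ is a torus $\TT=E^\times/K^\times$, where the quadratic field $E$ is ramified at the zeros of odd order of $\Gamma(u)$. So $E$ has genus $g_E\geq T/2-1$, and it is ramified at some $v\nmid\delta$.

Let $\cU\subset G(\Ad)$ be the stabilizer of all the cosets $c_u+V_{3,v}$. It suffices to show that $\TT(\Ad)h$ meets $G(K)\cU$. Indeed, if $\tau h\in\gamma\cU$, then $\gamma^{-1}x-c_u$ solves \eqref{slice}.

For $v\nmid\delta$ we have $\cU_v\cong\PGL_2(O_v)$. For $v\mid\delta$, the group $\cU_v$ contains the elements congruent to $1$ modulo $\delta^2$ in the stabilizer of a maximal lattice containing $V_{3,v}$. Each class in $G(K)\backslash G(\Ad)/\cU$ gives a bundle of degree $3T-\frac12\deg\delta$ whose summands have degree at most $T$. The class is determined, up to two choices, by a Gram matrix with $O(m_4)$ coefficients and an element of the discriminant group. So the number of classes and the orders of their automorphism groups are at most $q^{O(m_4)}$. Each class thus has measure at least $q^{-O(m_4)}$, for the invariant probability measure.

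Choose an orthonormal basis of the functions on the classes, consisting of characters and of factorizable forms in infinite-dimensional automorphic representations. By the spectral expansion of the indicator function of the trivial class, we must show that
\begin{equation}\label{spectral}
\sum_\varphi\overline{\varphi(1)}\,P(\varphi)\neq0,\qquad P(\varphi)=\int_{\TT(K)\backslash\TT(\Ad)}\varphi(\tau h)\,d\tau,
\end{equation}
where $d\tau$ has mass one. The constant function contributes $1$. The only other character trivial on $\TT(\Ad)$ comes from the quadratic character $\psi_E$ of $E$. It is not $\cU$-invariant, because $E$ ramifies outside $\delta$.

Let $\varphi=\otimes\varphi_v$ lie in an infinite-dimensional $\pi$, with unit vectors $\varphi_v$. We use Waldspurger's formula, proved over function fields by Chuang and Wei~\cite{CW}. It expresses $|P(\varphi)|^2$ as a ratio of $L$-values times normalized local integrals of matrix coefficients, which equal one when all data are unramified. The local $L$-factors at the remaining $O(T)$ places are bounded above and below, by temperedness. So it gives
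\[|P(\varphi)|^2\leq2^{O(T)}q^{O(1)-g_E}\,\frac{|L(\frac12,\pi)L(\frac12,\pi\otimes\psi_E)|}{L(1,\psi_E)^2\,|L(1,\operatorname{Ad}\pi)|}\prod_{v\mid\delta\Gamma(u)}\int_{\TT(K_v)}\big|\langle\pi_v(h_v^{-1}\tau h_v)\varphi_v,\varphi_v\rangle\big|\,d\tau .\]
Here the local measures give the maximal compact subgroups volume one, which accounts for the factor $q^{-g_E}$.

The $L$-functions have degree $O(T)$ and satisfy the Riemann hypothesis~\cite{Dri,Del}. So their ratio is at most $2^{O(T)}$. A local integral is at most one if $\TT(K_v)$ is compact. If the torus is split, an element of translation length $i$ moves every vertex of the tree by at least $i$. The bound of~\cite{CHH} for tempered matrix coefficients then shows that the integral is
\[\ll|v|^{O(\ord_v\delta)}\sum_{i\geq0}(i+1)|v|^{-i/2}\ll|v|^{O(\ord_v\delta)} .\]
Hence the non-constant terms of \eqref{spectral} total at most $2^{O(T)}q^{O(m_4)-T/4}$. This is less than $1$ if $\eta$ is small and $q$ is large.
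\end{proof}

\section{Strong approximation and the diameter}\label{final}
We now identify $N(V)$ with its mean by iterating Proposition~\ref{compare}, and then deduce the bound for the graphs.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $V$ be the model of Lemma~\ref{model}. By Proposition~\ref{thin}, we may assume that $m_4\geq\eta T$. Choose a prime $p\nmid fg\Delta$ of degree $d=\lfloor\eta T/20\rfloor$ modulo which $\Delta$ is a square. It exists by Weil's bound, since $K(\sqrt\Delta)$ has genus at most $\beta$ and only $O(T)$ primes are excluded.

We may write $V_p=\Hom(\Lambda,\Lambda')$, with $F$ a multiple of the determinant. Changing $V$ only at $p$, choose a chain of models
\[V=V_0\subset V_1\subset V_2\subset\cdots,\qquad V_{j+2}=V_j(p),\]
in which each $V_j$ has the form $V_{j+1}^\Pi$. The invariants of $V_j$ are $T_j=T+jd/2$, $n$ and $\chi+jd$. We have
\[m_4(V_{j+1})\geq\eta T+jd/2\geq\eta T_j,\qquad T_j-n+d/2\geq(j+1)d/2\geq\eta T_j/50 .\]
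So Proposition~\ref{compare} applies with $V^+=V_{j+1}$ for every $j\geq0$.

Put $N_j=N(V_j)$ and $N_{-1}=0$. Note that $V_1(-p)$ contains no solution, because $p\nmid f$. A nonzero isotropic vector modulo $p$ lies in exactly one plane of a ruling, and the zero vector lies in all of them. Therefore
\[N_{j+1}+|p|N_{j-1}=\sum_\Pi N(V_{j+1}^\Pi)=(|p|+1)(N_j+E_j),\qquad|E_j|\leq2^{O(T_j)}|p|^jq^{\chi-cT_j}.\]
Equivalently, $N_{j+1}-N_j=|p|(N_j-N_{j-1})+(|p|+1)E_j$. For $q$ large, it follows that $|p|^{-j}(N_j-N_{j-1})$ tends to a limit $A$ with
\begin{equation}\label{limit}
|N(V)-A|\leq q^{\chi-cT/2},\qquad A=\lim_{j\to\infty}\frac{N_{2j}}{1+|p|+\dots+|p|^{2j}} .
\end{equation}

We claim that $A=\mu(V)$. A solution $x$ of $V_{2j}$ has unit determinant at $p$. So it lies in $\Hom(\Lambda'',\Lambda')$ for exactly one $\Lambda''$ of the same volume as $\Lambda$, namely $x^{-1}\Lambda'$. The lattices $\Lambda''$ allowed are the $1+|p|+\dots+|p|^{2j}$ vertices at even distance at most $2j$ from $\Lambda$. Thus the quotient in \eqref{limit} is the average of $N$ over this ball in the tree of the first factor of $\Spin(F)(K_p)=\SL_2(K_p)\times\SL_2(K_p)$. By symmetry it is also the average over the ball for the second factor.

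The same holds for every $hV$, and $h\mapsto N(hV)$ is a function on a finite set of double cosets. By the spectral theorem, its ball averages for either factor converge to its orthogonal projection onto the functions invariant under that factor. The two limits agree, so the limit is invariant under $\Spin(F)(K_p)$. By strong approximation~\cite{Pra} it is constant, and hence equal to the mean $\mu(V)$.

By \eqref{mean} and \eqref{limit},
\[N(V)\geq q^\chi\big(2^{-O(T)}-q^{-cT/2}\big),\]
which is positive once $q$ exceeds an absolute constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{graphs}]
We follow the deduction in \cite[\S1]{SZ1}. Up to powers of $t$, the words in Morgenstern's generators are the integral quaternions $x$ with $F_M(x)=t^h$ and $(x_1,x_2)\equiv(1,0)\bmod(t-1)$. Such an $x$ is a word of length at most $h$~\cite{Mor}.

Let a vertex be represented by a word $w$ of norm $t^{h_0}$. For $h\equiv h_0\bmod2$, consider \eqref{maineq} with $f=t^h$, modulus $(t-1)g$ and $\lambda\equiv t^{(h-h_0)/2}w$. The vector $t^{(h-h_0)/2}w$ is a local solution away from $t$, and any word of length $h$ is one at $t$. Here $f^\flat=f$, $\deg\Delta=2$ and $\omega=0$. So Theorem~\ref{main} gives a solution for some $h=4\deg g+O(1)$. It represents the same vertex as $w$, which is therefore within distance $h$ of the identity. For irreducible $g$ we have $\log_q|X^{q,g}|=3\deg g+O(1)$.
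\end{proof}

\end{document}
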